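\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\sm}{\smallsetminus}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\artanh}{\operatorname{artanh}}

\begin{document}

\title[Real Feigenbaum Julia sets of large period]
{All but finitely many real stationary Feigenbaum Julia sets\\ have Hausdorff dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an infinitely renormalizable real quadratic polynomial has a Julia set of zero area as soon as its renormalization periods exceed an absolute constant. If its combinatorics is also periodic, the Hausdorff dimension is less than two. Hence the dimension is less than two for all but finitely many real stationary combinatorics. The new case is that of long saddle-node cascades, where the geometry stays bounded and no parameter is small. The proof compares landing and escape probabilities in Bergman spaces, so that no distortion constants accumulate.
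\end{abstract}

\maketitle

\section{Introduction}

The size of a Feigenbaum Julia set is decided by a competition between orbits that fall towards the critical point and orbits that escape from it \cite{AL2}. Either side can win. Near the Chebyshev combinatorics the dimension is close to $1$ \cite{AL1}, while some complex combinatorics give positive area \cite{AL3,DL} (see \cite{BC} for the first quadratic Julia sets of positive area).

A basic question remains: {\it can the Julia set of a real quadratic polynomial $f_c:z\mapsto z^2+c$ have positive area, or, in the Feigenbaum case, dimension $2$?} Only infinitely renormalizable maps can have positive area \cite{L1,Sh}. Among these, the answer is known to be negative for high combinatorics \cite{Y,AL1,AL2}, and for period doubling by the computer-assisted work of Dudko and Sutherland \cite{DS}. We reduce the stationary case to finitely many maps.

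\begin{thm}\label{dim}
There is $\bar p$ with the following property. If $f_c$, $c\in\R$, is infinitely renormalizable with periodic combinatorics and all its renormalization periods are at least $\bar p$, then $\HD(J(f_c))<2$.

In particular, $\HD(J(f_c))<2$ for all but finitely many real Feigenbaum polynomials with stationary combinatorics.
\end{thm}

For the area, the combinatorics need be neither periodic nor bounded.

\begin{thm}\label{area}
If $c\in\R$ and $\area J(f_c)>0$, then $f_c$ is infinitely renormalizable and infinitely many of its renormalization periods are smaller than $\bar p$.
\end{thm}

Both theorems come from an estimate for a Poincar\'e series. Let $K_n\ni0$ be the $n$-th little Julia set and $I_n=K_n\cap\R$. Let $\Xi_n$ be the sum of $|Df_c^k(x)|^{-2}$ over all $k\ge0$ and all $x\in f_c^{-k}(0)$ whose orbit avoids $K_n$ before time $k$.

\begin{thm}\label{decay}
If $f_c$, $c\in\R$, is infinitely renormalizable with all periods at least $\bar p$, then $|I_n|^2\,\Xi_n\le C\,(0.96)^n$ with an absolute constant $C$.
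\end{thm}

The proof has three ingredients. First, the ratio of the landing probability to the escape probability does not increase along a suitable nest of domains, however long the nest is (Proposition \ref{Z}). Second, explicit bounds on the moduli persist along this nest (Proposition \ref{persist}). Third, a long saddle-node cascade improves these bounds by a universal factor, computed in the basin of $z^2+1/4$ (Proposition \ref{gain}).

\medskip
{\it Remarks.} (1) The results of \cite{Y,AL1,AL2} rest on large moduli. For real maps, large moduli correspond to a large {\it essential} period \cite{L2}. The period can also be large because the critical orbit lingers near an almost parabolic cycle. Then the moduli stay bounded \cite{LY,H}. This is the real counterpart of the near-neutral regime that produces positive area in \cite{AL3,DL}. Theorem \ref{area} shows that on the real line it does not.

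(2) We do not settle the question for periods below $\bar p$, and we do not compute $\bar p$. The numerical inequalities below are elementary and need no computer.

(3) Comparing landing with escape is the method of \cite{AL2}. It is carried out numerically for single maps in \cite{DS,Z}. Our bookkeeping of moduli adapts the asymmetric moduli of Lyubich \cite{L2} and the separation estimates of Graczyk and \'Swi\k{a}tek \cite{GS}. Nests of children are used as in \cite{AKLS}. Bounding areas by moduli goes back, in this subject, to McMullen's argument in \cite{BH}.

\section{Basic concepts}

\subsection{Notations}
We write $\D_r=\{|z|<r\}$ and $\D=\D_1$. For an open interval $J$, let $\C_J=\C\sm(\R\sm J)$ and let $D(J)$ be the round disk with diameter $J$. The {\it lens} of angle $\theta$ over $J$ is bounded by the two circular arcs that meet $\R$ at the ends of $J$ at angle $\theta$. By the Schwarz Lemma, a real holomorphic map $\C_J\to\C_{J'}$ sends it into the lens of the same angle over $J'$. In particular it sends $D(J)$ into $D(J')$.

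A {\it real disk} is a simply connected domain $A\ne\C$ symmetric in $\R$. Its {\it trace} $A\cap\R$ is an interval. We denote by $\rho_A$ its hyperbolic density and by $d_A$ its hyperbolic distance, with $d_\D(0,r)=\artanh r$. Double covers of real disks are always holomorphic, branched at one point, and real-symmetric.

\subsection{Real renormalization}\label{ren}
We refer to \cite{DH,Mc1} for quadratic-like maps. Let $f=f_c$ be real and infinitely renormalizable. Let $g$ be one of its renormalizations (possibly $f$ itself), rescaled so that its invariant interval is $[-1,1]$, $g(\pm1)=1$ and $g(0)<0$. Let $K$ be the Julia set of $g$ and let $p$ be its renormalization period. Let $K'$ be the next little Julia set, and $I'=K'\cap\R=[-\beta,\beta]$. We always assume $p\ge3$. Then the sets $g^j(K')$, $0\le j<p$, are disjoint.

We have $\chi(g(z))=z^2$, where $\chi$ is a real increasing branch. It extends univalently to $\C_J$ for every interval $J$ over which it continues, because all critical values of iterates of $f$ are real. Call $g$ {\it wide} if this holds for $J=(-10,10)$. The polynomial $f$ is wide. We write $g^{-1}(E)=\{z: z^2\in\chi(E)\}$.

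Let $-\alpha$ be the negative fixed point of $g$. We use the following result of Lyubich \cite[Theorem V and \S8]{L2}; see also \cite[\S5]{LY}. It combines two facts. A large essential period gives a large modulus. If the essential period and the lengths of the saddle-node cascades are bounded, then so is the period. (The required a priori bounds are in \cite{LvS,LY}.)

\begin{thm}\label{lyubich}
Given $M_0$ and $n_0$, there is $\bar p$ such that for $p\ge\bar p$ one of the following holds.
\begin{enumerate}
\item[(A)] $g^p$ has a quadratic-like restriction with Julia set $K'$ and modulus at least $M_0$.
\item[(B)] The real principal nest of $g$ has a saddle-node cascade of length at least $n_0$. That is, there is a symmetric interval $T\subset(-\alpha,\alpha)$, to which $0$ first returns at a time $q<p$, such that, after conjugating by $z\mapsto -z$ if necessary, $G=g^q$ satisfies
$$0<G(0)<\dots<G^{n_0}(0)\in T$$
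and is increasing on $[0,G^{n_0-1}(0)]$.
\end{enumerate}
\end{thm}

\subsection{A nest of children}\label{nest}
Let $g$ be wide. Put $\alpha_1=\alpha$ and $\alpha_{j+1}=\sqrt{\chi(\alpha_j)}$, so that $\alpha_j\nearrow1$, and let $J_j=(\alpha_j,\alpha_{j+1})$. Since $p\ne2$, we have $g(0)\in-J_j$ for some $j\ge2$. Set
$$V_0=\D_\alpha,\qquad Y=V_0\cup\bigcup_{j\ge1}D(\pm J_j),\qquad \Omega=\text{the interior of the convex hull of }\D_{0.8}\cup\{\pm1\}.$$
Lemma \ref{first}, which is independent of \S\S3--4, shows that $g^{-1}(Y)\subset Y\subset\Omega$. In particular $K\subset\overline\Omega$. From now on orbits are followed only while they stay in $Y$.

A {\it pullback} is a component of $g^{-k}(V_0)$. Two pullbacks that meet are nested, and the one with larger $k$ is inside. A pullback that meets $\R$ is a real disk, and we call it {\it real}. The ends of its trace are preimages of $\pm\alpha$. So it contains every interval $g^j(I')$ that it meets.

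Let $V\ni0$ be a pullback. The points whose orbits meet $V$ form a disjoint union of {\it landing domains} (including $V$), each mapped conformally onto $V$. The points of $V$ that come back to $V$ form a disjoint union of {\it return domains}. The {\it central} one contains $0$ and covers $V$ twice. The others cover it conformally.

A pullback $W\ni0$ is a {\it child} of $V$ if some iterate $H=g^t:W\to V$ is a double cover. The intermediate images of $W$ do not contain $0$, so they are disjoint from $W$. Hence the return domains of $W$ are the components of $H^{-1}(L)$, where $L\subset V$ runs over the landing domains of $W$.

Given $W$, let $F:U\to W$ be its central return branch, and let $U^k=F^{-k}(W)$. Call $W$ {\it terminal} if $F^k(0)\in U$ for all $k$. Otherwise let $N\ge1$ be the first moment with $F^N(0)\notin U$. Then $U^0,\dots,U^N$ are real disks, and $F^N(0)$ lies in a non-central return domain $D_*$. Let
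$$W'=\text{the component of $F^{-N}(D_*)$ containing }0.$$
It is a child of $W$.

Our nest is $W_{-1}=V_0$, $W_0=$ the central return domain of $V_0$, and $W_{i+1}=W_i'$. Let $g^{t_i}:W_i\to W_{i-1}$ be the double covers. Every return to $W_i$ takes time at least $t_i$, so $t_{i+1}\ge2t_i$. Since $g^p(0)\in I'\subset W_i$, we also have $t_i\le p$. Therefore the nest ends at a terminal domain. There $F$ has a periodic interval, so $F=g^p$ by minimality of $p$.

\section{Recursive estimate for the moduli}

\subsection{Two moduli}
For real disks $A\subset B$, let $M(A,B)$ be the supremum of $\log R$ over annuli conformal to $\{1<|z|<R\}$ that surround $A$ in $B$ (zero if there are none). Call $\rho_B(x)/\rho_A(x)$ the {\it contraction} of $A$ in $B$ at $x$, and put
$$m(A,B)=\inf_{x\in A\cap\R}\log\frac{\rho_A(x)}{\rho_B(x)}.$$
In this section $\ell$ stands for either $M$ or $m$. Both are nonnegative and invariant under real conformal maps, and $\ell(A,C)\ge\ell(A,B)+\ell(B,C)$ for $A\subset B\subset C$.

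\begin{lemma}\label{half}
Let $H:\tilde B\to B$ be a double cover, $A\subset B$ a real disk, and $\tilde A$ a real component of $H^{-1}(A)$. Then $\ell(\tilde A,\tilde B)\ge\ell(A,B)/2$. More precisely, the contraction of $\tilde A$ in $\tilde B$ at a real point $z$ is at most the square root of the contraction of $A$ in $B$ at $H(z)$.
\end{lemma}

\begin{proof}
For $M$, cut an annulus along the core-parallel curve through the critical value $v$, if it contains $v$. Each part lifts with degree at most two.

For $m$, remove from $A$ and $B$ the closed real half-line issuing from $v$ on the side not covered by $H(\tilde B\cap\R)$. Call the results $A^\circ\subset B^\circ$. At real points,
$$\rho_{\tilde B}^2=|H'|^2\,(\rho_B\,\rho_{B^\circ})\circ H,$$
as one checks for $H(z)=z^2$ and $B=\C_{(-\infty,1)}$. The same formula holds for $\tilde A$, trivially so if $v\notin A$. Divide the two formulas and use $\rho_{B^\circ}\le\rho_{A^\circ}$.
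\end{proof}

\subsection{Separation}
Let $L,L'\subset V$ be disjoint real disks. Let $[L'\rangle$ be the smallest closed real half-line that contains the trace of $L'$ and misses $L$. Define $[L\rangle$ symmetrically. A triple $(c,a,b)$ of nonnegative numbers is {\it admissible} for $(L,L')$ in $V$ if there are real disks $L\subset\Delta\subset V$ and $L'\subset\Delta'\subset V$ with
$$\ell(\Delta,V)\ge c,\qquad \ell(\Delta',V)\ge c,\qquad \ell(L,\Delta\sm[L'\rangle)\ge a,\qquad \ell(L',\Delta'\sm[L\rangle)\ge b.$$
The pair is {\it $s$-separated} in $V$ if $c+a+b\ge s$ for some admissible triple. We use three rules.

\begin{itemize}
\item[(S1)] If $(c,a,b)$ is admissible, then $\ell(L,V)\ge c+a$ and $\ell(L',V)\ge c+b$. If $\ell(L,V)$ and $\ell(L',V)$ are both at least $s$, then $(s,0,0)$ is admissible.
\item[(S2)] Replacing $V$ by $V_1\supset V$ adds $\ell(V,V_1)$ to $c$. Replacing $L$ by $L_1\subset L$ adds $\ell(L_1,L)$ to $a$, and likewise for $L'$.
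\item[(S3)] Let $\tilde L,\tilde L'$ be real lifts of $L,L'$ under a double cover $\tilde V\to V$. Then $(c/2,a/2,b/2)$ is admissible for them in $\tilde V$. If the critical value lies in $L$, then so is $(c/2,a/2,b)$.
\end{itemize}

The first two are immediate. For (S3), lift $\Delta$ and $\Delta\sm[L'\rangle$ and apply Lemma \ref{half}. The trace of the second lift is an interval that meets $\tilde L$ and misses $\tilde L'$, so it misses $[\tilde L'\rangle$. The same applies to $\Delta'$. If the critical value is in $L$, then $\Delta'\sm[L\rangle$ lifts conformally.

\subsection{Persistence}
Let $W$ be a child of $V$ and $\sigma>0$. The pair $(V,W)$ is {\it $\sigma$-good} for $\ell$ if the real landing domains $L\subset V$ of $W$ have the following properties.
\begin{itemize}
\item[(G1)] $\ell(L,V)\ge\sigma/2$.
\item[(G2)] Any two of them are $\sigma$-separated in $V$.
\item[(G3)] The inverse branch $W\to L$ extends to a conformal map $\Delta\to\Delta_L\subset V$ of a real disk $\Delta=-\Delta\supset W$, with $2\ell(W,\Delta)+\ell(\Delta_L,V)\ge\sigma$.
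\end{itemize}

\begin{prop}\label{persist}
If $(V,W)$ is $\sigma$-good and $W$ is not terminal, then $(W,W')$ is $\sigma$-good.
\end{prop}

\begin{proof}
{\it Step 1: return domains.} Let $H:W\to V$ be the double cover. Let $2\mu=\ell(L_0,V)$, where $L_0$ is the landing domain containing $H(0)$. By (G1) and Lemma \ref{half},
\begin{equation}\label{mu}
\mu\ge\sigma/4,\qquad \ell(U^{k+1},U^k)\ge2^{-k}\mu\quad(0\le k<N).
\end{equation}
Let $D$ be a real non-central return domain of $W$. Lift a triple for $(L_0,H(D))$ by (S3). By (S1), we get a triple $(c,a,b)$ for $(U,D)$ in $W$ with
\begin{equation}\label{triple}
c+a\le\mu,\qquad \mu+c+a+b\ge\sigma,\qquad\text{and hence}\qquad b\ge\sigma-2\mu.
\end{equation}
Two distinct real non-central domains $D,D'$ are $(\sigma-2\mu)$-separated in $W$. Indeed, if $H(D)\ne H(D')$, then (S3) gives $\sigma/2\ge\sigma-2\mu$. If $D'=-D$, then $(0,b,b)$ is admissible.

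\smallskip
{\it Step 2: pieces.} A {\it piece} of level $k\ge0$ is a component of $F^{-k}(D)$, where $D$ is a non-central return domain. Distinct pieces are disjoint. A piece is {\it critical} if some $F^j$, $j\ge0$, maps it onto $W'$, and {\it regular} otherwise. A regular piece is mapped conformally onto $W$ by an iterate of $g$, without meeting $W'$ on the way. So a landing domain of $W'$ in $W$ is either a critical piece, or lies in a regular piece and is mapped to a landing domain with smaller landing time.

Every real piece $P$ has $\ell(P,W)\ge\sigma-2\mu$, and $\ell(P,W)\ge\max(\sigma/2,\mu)$ if $P\subset U$. This follows by induction on the level from \eqref{triple} and
$$\ell(P,W)\ge\mu+\tfrac12\ell(F(P),W).$$
Consequently every real landing domain $L$ of $W'$ satisfies
\begin{equation}\label{single}
\ell(L,W)\ge\max(\sigma/2,\mu),\quad\text{and}\quad \ell(L,P)\ge\max(\sigma/2,\mu)\ \text{ if $L$ lies in a regular piece $P$.}
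\end{equation}
This proves (G1).

Next, two distinct real pieces $P,P'$ are separated in $W$ by at least
\begin{equation}\label{pieces}
\sigma-2\mu,\qquad \sigma-\mu,\qquad \sigma/2,
\end{equation}
according as none, one or both of them lie in $U$. The first two cases are Step 1. In the third, if $P'=-P$ use (S1). Otherwise (S3), (S2) and induction on the level give $\mu+(\sigma-2\mu)/2$.

Now consider two real landing domains of $W'$. If they lie in the same regular piece, induction on the landing time shows that they are $\sigma$-separated. If they lie in different pieces, not both critical, this follows from \eqref{single}, \eqref{pieces} and (S2). Similarly, (G3) reduces to critical pieces.

\smallskip
{\it Step 3: critical pieces.} For $L=W'$, property (G3) holds with $\Delta=W$. Every other critical piece is an image of $W'$ under a composition of the two conformal branches $F^{-1}:U^N\to\Lambda_\pm\subset U^N$. We may assume that $\Lambda_\pm$ are real, since otherwise $W'$ is the only real critical piece.

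Let $(c,a,b)$ be the triple \eqref{triple} for $D_*$ and let $\epsilon=2^{1-N}$. Applying (S3) $N-1$ times, with the critical value in the first domain, gives the triple $(\epsilon c,\epsilon a,b)$ for $(U^N,F(W'))$ in $U^{N-1}$. One more lift, now with the critical value in $F(W')$, gives the triple $(\epsilon c/2,\epsilon a,b/2)$ for $(\Lambda_\pm,W')$ in $U^N$. In particular $\ell(W',U^N)\ge(\epsilon c+b)/2$. Hence also $\ell(E,\Lambda_\pm)\ge(\epsilon c+b)/2$ for each real critical piece $E\subset\Lambda_\pm$.

It follows that any two real critical pieces are $(\epsilon(c+a)+b)$-separated in $U^N$. If one of them is $W'$, use (S2). If they lie in $\Lambda_+$ and $\Lambda_-$, use (S2) and the triple $(\epsilon c/2,\epsilon a,\epsilon a)$ for $(\Lambda_+,\Lambda_-)$. If they lie in the same $\Lambda_\pm$, apply $F$ and induct. By \eqref{mu}, $\ell(U^N,W)\ge(2-\epsilon)\mu$, and by \eqref{triple},
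$$\epsilon(c+a)+b+(2-\epsilon)\mu\ge\mu+c+a+b\ge\sigma.$$
This proves (G2). The same inequality gives $2\ell(W',U^N)+\ell(\Lambda_\pm,W)\ge\sigma$, which is (G3) with $\Delta=U^N$.
\end{proof}

\section{Recursive estimate for the areas}

\subsection{Bergman densities}
A {\it density} on a domain $V$ is a probability measure $|u|^2\,dA$ with $u$ holomorphic on $V$. For $E\subset V$, let $\|E\|_V$ be the supremum of the masses that densities give to $E$. This number is conformally invariant. For example, $\|\D_r\|_\D=r^2$.

\begin{lemma}\label{berg}
\begin{enumerate}
\item $\|A\|_B\le e^{-2M(A,B)}$ for real disks $A\subset B$.
\item The lens of angle $\theta\le\pi/2$ over $J$ has norm at most $2\theta/\pi$ in $D(J)$.
\item If $H:W\to V$ is a double cover and $E\subset V$, then $1-\|H^{-1}E\|_W\ge\frac12(1-\|E\|_V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Parametrize an annulus around $A$ by the logarithmic radius $s$. Let $S(s)$ be the area enclosed by the level curve and $\lambda(s)$ its length, both in the metric $|u\,dz|$. Then $S'\ge\lambda^2/2\pi$ by Cauchy--Schwarz, and $\lambda^2\ge4\pi S$ by Carleman's inequality \cite{C}. So $S'\ge2S$.

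(2) Map $D(J)$ onto the strip $|\operatorname{Im}z|<\pi/2$, so that the lens becomes $|\operatorname{Im}z|<\theta$. The integral of $|u|^2$ over the two lines $\operatorname{Im}z=\pm y$ is even and convex in $y$. So it increases with $|y|$.

(3) We may take $H(z)=z^2$ on $\D$. Let $X=\D\sm E$ and $\xi=1-\|E\|_\D$. Even and odd functions are orthogonal on $H^{-1}X$ and on $\D$, so we treat them separately. For $u=2z\,w(z^2)$, the mass of $H^{-1}X$ is the fraction of $\int_\D|w|^2$ carried by $X$, which is at least $\xi$. For $u=w(z^2)$, we need the fraction of $\int_\D|w(\zeta)|^2/|\zeta|$ carried by $X$. Now
$$\int_X\frac{|w|^2}{|\zeta|}\ \ge\ \int_X|w|^2\ \ge\ \xi\int_\D|w|^2\ \ge\ \frac\xi2\int_\D\frac{|w|^2}{|\zeta|},$$
where the last step is checked on monomials.
\end{proof}

\subsection{Landing and escape}
For pullbacks $0\in W\subset V$, put
\begin{gather*}
\tau(V,W)=\|\{z\in V:\text{the orbit of $z$ meets }W\}\|_V,\qquad
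\eta(W)=\|\{z\in Y:\text{the orbit of $z$ meets }W\}\|_\Omega,\\
\xi(W)=1-\|\{z\in W:\text{the orbit of $z$ returns to }W\}\|_W,\qquad Z(W)=\eta(W)/\xi(W).
\end{gather*}
Landing domains are disjoint conformal copies. Hence $\eta(W)\le\eta(V)\tau(V,W)$, and $\tau$ is submultiplicative along nested pullbacks. If $W$ is a child of $V$, Lemma \ref{berg}(3) gives
\begin{equation}\label{child}
\xi(W)\ge\frac{1-\tau(V,W)}2,\qquad Z(W)\le\frac{2\,\eta(V)\,\tau(V,W)}{1-\tau(V,W)}.
\end{equation}

Let $X\subset V$ be a pullback containing the central return domain of $V$, with $\|X\|_V\le x$. Suppose that every density gives mass at least $\zeta$ to the points of $V\sm X$ that never return to $V$. The rest of $V\sm X$ consists of non-central return domains. So $\tau=\tau(V,X)$ satisfies $\tau\le x(1-\tau)+\tau(1-\zeta)$, that is,
\begin{equation}\label{odds}
\tau(V,X)\le\frac{x}{x+\zeta}.
\end{equation}

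\begin{prop}\label{Z}
Let $(V,W)$ be $\sigma$-good for $M$, where $e^\sigma=2.15$. If $W$ is not terminal and $\xi(W)>0$, then $\xi(W')>0$ and $Z(W')\le Z(W)$.
\end{prop}

\begin{proof}
Take $\mu$ from \eqref{mu}, and let $x=e^{-2\mu}$, $\xi=\xi(W)$ and $t=x/(x+\xi)$. By Lemma \ref{berg}(1) and \eqref{odds}, $\tau(W,U)\le t$. We will find $k\ge0$ with
\begin{equation}\label{k}
\tau(U,W')\le\frac1{1+(1-t)k}\qquad\text{and}\qquad 2x\le1+k.
\end{equation}
Then $1/\tau(W,W')-1\ge(1+k)(1-t)/t=(1+k)\xi/x$, and \eqref{child} gives
$$Z(W')\le\frac{2x}{1+k}\,Z(W)\le Z(W).$$

If $N\ge2$, then $W'$ lies in $U^2$, the central return domain of $U$. By \eqref{child}, $\xi(U)\ge(1-t)/2$. So \eqref{odds} gives \eqref{k} with $k=1/2$, because $x\le2.15^{-1/2}<3/4$.

Let $N=1$. Put $b=\max(\sigma-2\mu,0)\le\sigma/2$ and $y=e^{-2b}$. By \eqref{triple}, $M(D_*,W)\ge b$. Hence $\|D_*\|_W\le y$ and $\|W'\|_U\le e^{-b}$. Consider the points of $W\sm D_*$ whose orbits never meet $U$. They include the points that never return to $W$, and at least a fraction $1-t$ of each non-central return domain other than $D_*$. So every density gives them mass at least
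$$\xi+(1-t)(1-\xi-x-y)=(1-t)(1-y).$$
Their $F$-preimages lie in $U\sm W'$ and never return to $U$. By Lemma \ref{berg}(3), we may apply \eqref{odds} to $W'\subset U$ with $\zeta=(1-t)(1-y)/2$. This gives the first part of \eqref{k} with $k=\sinh b$. Finally,
$$\frac{2x}{1+k}\le\frac{2e^{b-\sigma}}{1+\sinh b}=\frac{4e^{-\sigma}}{2-(1-e^{-b})^2}\le\frac4{2.15\cdot1.89}<1.\qedhere$$
\end{proof}

\section{Renormalization with large period}

\subsection{Basic properties}
Throughout this section $g$ is wide and $p\ge3$.

\begin{lemma}\label{first}
We have $g^{-1}(Y)\subset Y\subset\Omega$. Moreover,
\begin{equation}\label{lengths}
\chi(-\alpha_2)-\chi(-1)\le0.577\,|\chi(-J_1)|,\qquad |\chi(-J_j)|\le0.4\,|\chi(-J_1)|\quad(j\ge2).
\end{equation}
\end{lemma}

\begin{proof}
Let $[x,z]$ denote the difference quotient of $\chi$. Since $\chi$ preserves the upper half-plane and is analytic on $(-10,10)$, the Nevanlinna representation gives
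$$[x,z]=\int\frac{d\nu(s)}{(1-sx)(1-sz)}$$
with $\nu\ge0$ supported in $[-0.1,0.1]$. Hence, for $x<y$,
\begin{equation}\label{dist}
\frac{10-y}{10-x}\le\frac{[x,z]}{[y,z]}\le\frac{10+y}{10+x}.
\end{equation}
We have $\chi(1)=1$, $\chi(-\alpha)=\alpha^2$ and $\chi(-1)\le0\le\chi(-\alpha_2)$. Thus $[-\alpha,1]=1-\alpha$, and
\begin{gather}
1-\alpha_2^2=(1-\alpha)[\alpha,1]\le(1-\alpha)^2\,\frac{10+\alpha}{10-\alpha},\label{a2}\\
\tfrac9{11}(\alpha_2-\alpha)(1-\alpha)\le|\chi(-J_1)|\le\alpha^2\le\chi(-\alpha)-\chi(-1)\le\tfrac{11}9(1-\alpha)^2.\label{a1}
\end{gather}
The right side of \eqref{a1} gives $\alpha<0.53$. Suppose $\alpha\le0.42$. Then \eqref{a2} gives
$$\Big(\frac{\alpha_2}{\alpha}\Big)^2\ge\frac{18-8\alpha-\alpha^2}{\alpha(10-\alpha)}>3.59,$$
and the left side of \eqref{a1} gives $\alpha\ge\frac9{11}\cdot0.89\cdot0.58>0.42$, a contradiction. So $\alpha>0.42$. Therefore $[\alpha,1]\le0.631$ and $\alpha_2\ge0.796$. Also, by \eqref{dist}, moving one argument within $[\alpha,1]$ or within $[-1,-\alpha]$ changes a quotient by a factor at most $1.065$.

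Now $(1-\alpha_2)/(1-\alpha)=[\alpha,1]/(1+\alpha_2)\le0.3514$. Hence $(1-\alpha_2)/(\alpha_2-\alpha)\le0.5417$ (using $0.631/1.796<0.35134$). Multiplying by $1.065$ gives the first inequality in \eqref{lengths}.

Next, $1-\alpha_3^2=(1-\alpha_2)[\alpha_2,1]\le0.204\cdot0.631\cdot1.065$, so $\alpha_3\ge0.928$. By \eqref{dist}, $[\alpha,\alpha_2]\le0.631\cdot11/10.796<0.643$. Thus
$$\frac{|\chi(-J_2)|}{|\chi(-J_1)|}\le1.065\,\frac{\alpha_3-\alpha_2}{\alpha_2-\alpha}=1.065\,\frac{[\alpha,\alpha_2]}{\alpha_2+\alpha_3}\le1.065\cdot\frac{0.643}{1.724}<0.4.$$
For $j\ge3$ the ratio is at most $1.065^2(1-\alpha_3)/(\alpha_2-\alpha)$. This is less than $0.22$, since $(1-\alpha_3)/(1-\alpha_2)=[\alpha_2,1]/(1+\alpha_3)<0.35$.

By the Schwarz Lemma, $g^{-1}(V_0)\subset D(\pm J_1)$ and $g^{-1}D(J_j)\subset D(\pm J_{j+1})$. By \eqref{lengths}, $\chi$ maps each $D(-J_j)$ into $\D_{\alpha^2}$. So $g^{-1}(Y)\subset Y$. Finally,
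$$\frac{1-\alpha_{j+1}}{1-\alpha_j}=\frac{[\alpha_j,1]}{1+\alpha_{j+1}}\ge\frac12\cdot\frac9{11}\cdot0.47>\frac19 .$$
So the radius of $D(J_j)$ is less than $0.8$ times the distance from its center to $1$. Together with $\alpha<0.8$, this gives $Y\subset\Omega$.
\end{proof}

Put $\sigma_0=\log2.15$, $\sigma_1=\log3.45$ and $\sigma_2=\log43$.

\begin{lemma}\label{start}
The pair $(V_0,W_0)$ is $\sigma_0$-good for $M$ and $\sigma_1$-good for $m$. Moreover $\xi(W_0)>0$ and $Z(W_0)\le9.6$.
\end{lemma}

\begin{proof}
By \eqref{lengths}, the set $O=\bigcup_{j\ge2}g^{-1}D(-J_j)$, which contains $W_0$, lies in $\D_{0.76\alpha}$. So it lies in the lens of angle $\theta=2\arctan0.76$ over $(-\alpha,\alpha)$. Let $z\in V_0\sm O$ be a point whose orbit meets $W_0$. Then $g(z)\in D(-J_1)$ and $g^2(z)\in V_0$. The two corresponding branches of $g^{-2}$ are real self-maps of $\C_{(-\alpha,\alpha)}$, so they preserve the lens. By induction on the landing time, $z$ is in the lens. Lemma \ref{berg}(2) gives $\tau(V_0,W_0)\le2\theta/\pi<0.8275$, and \eqref{child} gives $Z(W_0)\le9.6$.

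The map $z\mapsto z^2/\alpha^2$ is a double cover $V_0\to\D$. It sends $W_0$ into $D(T)$, where $T=(-A,B)\ni0$ is one of the intervals $\alpha^{-2}\chi(-J_j)$, $j\ge2$. It sends the trace of $W_0$ onto $[0,B)$. By \eqref{lengths}, $A+B\le0.4(1-B)$. A real automorphism of $\D$ takes $T$ to an interval $(-e,0)$ with $e\le0.4$. We make three computations.

First, $M(D(T),\D)=\log(1/r)$, where $2r/(1+r^2)=e$. So $r<0.21$, and $M(W_0,V_0)\ge\sigma_0$ by Lemma \ref{half}.

Second, let $x\in[0,B)$ and $d=(B-x)/(1-x)$. The contraction of $D(T)$ in $\D$ at $x$ equals
$$\frac{2(x+A)(B-x)}{(A+B)(1-x^2)}\le\frac{2d(1-3.5d)}{1-d}\le12-2\sqrt{35}<0.168.$$
Hence $\mu_0:=m(W_0,V_0)\ge\frac12\log(1/0.168)$.

Third, the contraction of $D((-e,0))$ in $\D\sm[0,1)$ at $-d$ equals $\frac{(1-d/e)(1+d)}{2(1-d)}\le\frac12$. So $W_0$ has $m$-modulus at least $\frac12\log2$ in $V_0$ slit along the two real half-lines issuing from the ends of the trace of $W_0$.

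Every landing domain $L\ne W_0$ in $V_0$ is the image of $W_0$ under a composition of non-central inverse branches, and these are conformal on $V_0$. This gives (G1), and (G3) with $\Delta=V_0$, for both moduli. For $M$, (G2) follows from (S1). For $m$, the triple $(0,\frac12\log2,\mu_0)$ is admissible for $(W_0,L)$. The triple $(0,\mu_0,\mu_0)$ is admissible for landing domains in different non-central return domains. Pairs in the same return domain are handled by induction. It remains to note that $\sqrt{2/0.168}>3.45$.
\end{proof}

By Propositions \ref{persist} and \ref{Z}, for every domain of the nest,
\begin{equation}\label{all}
(W_{i-1},W_i)\text{ is $\sigma_0$-good for $M$ and $\sigma_1$-good for $m$,}\qquad Z(W_i)\le9.6.
\end{equation}

\subsection{Saddle-node cascades}
Call a non-terminal domain $W$ {\it saddle-node} if $F$ has no real zero in $U$.

\begin{prop}\label{gain}
There is an absolute $N_0$ with the following property. If $W=W_i$ is saddle-node with $N\ge N_0$, then $(W,W')$ is $\sigma_2$-good for $m$.
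\end{prop}

\begin{proof}
We use the notation of the proof of Proposition \ref{persist}, with $\ell=m$ and $\sigma=\sigma_1$. We may assume $v=F(0)>0$. Then $F\ge v$ and $F(x)>x$ on the trace of $U$.

The only real critical piece is $W'$. So every real landing domain is an image of $W'$ under a branch conformal on $W$. As in Step 2 of that proof, it suffices to show that
\begin{equation}\label{goal}
m(W',W)\ge\sigma_2/2,\quad\text{and $W'$ is $(\sigma_2/2)$-separated in $W$ from every other real piece.}
\end{equation}
By (S1), it would also suffice to have $m(W',W)\ge\sigma_2$.

Suppose the proposition fails along a sequence with $N\to\infty$. Uniformize $W$ by $\D$, preserving $0$ and $\R$. By \eqref{all} and \eqref{mu}, $M(U,W)\ge\sigma_0/4$, so $U\subset\D_r$ with an absolute $r<1$. Write $\chi_F(F(z))=z^2$ with $\chi_F:\D\to\D$ univalent, and pass to a limit. If the limit is constant, then $U^2$ shrinks to $0$ and $m(W',W)\to\infty$, a contradiction.

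Otherwise the maps $F$ converge to a real quadratic-like map $F_\infty$. Its critical orbit is monotone and does not escape, and $F_\infty(x)\ge x$ on $\R$. So it has a fixed point of multiplier $1$, and it is hybrid equivalent to $z^2+1/4$. Let $\mathcal B$ be the interior of its filled Julia set. Let $X:\mathcal B\to\C_{(0,\infty)}$ be the increasing real uniformization with $X(0)=1$. In this coordinate $F_\infty$ is the standard parabolic Blaschke product, namely
$$X\mapsto X+2+1/X,$$
and its critical value is $4$.

\smallskip
{\it The model computation.} Let $s\ge1$, $s'=s+2+1/s$, and $x\in(s,s')$ with $x\ge4$. The contraction of $\C_{(s,s')}$ in $\C_{(0,\infty)}$ at $x$ is
$$\frac{(x-s)(s'-x)}{x(s'-s)}.$$
As a function of $x$, it is largest at $x=s+1$. For $s\ge3$ it is therefore at most $1/(2s+1)\le1/7$. For $s\le3$ it is at most
$$\frac{(4-s)(s-1)^2}{4(2s+1)}<0.1474,$$
the maximum being at $s=(5+\sqrt{297})/8$. If $s\le4$, replacing $\C_{(0,\infty)}$ by $\C_{(0,10^4)}$ multiplies the contraction by less than $1.001$. Let $z_*=X^{-1}(10^4)$.

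The domains $F_\infty^{-h}(\D)$, marked at $0$, converge to $\mathcal B$ in the Carath\'eodory sense as $h\to\infty$. For fixed $h$, the domains $U^h$ converge to $F_\infty^{-h}(\D)$. So the uniformizations converge on compact subsets of the trace of $\mathcal B$. Let $(-e_k,e_k)$ be the trace of $U^k$. Then $F(e_{k+1})=e_k$ and $e_N\le v<e_{N-1}$. Put
$$S_k=U^h\cap\C_{(e_{k+1},e_k)}\qquad(h\le k<N).$$
Fix a large $h\ge8$, and then go far along the sequence. With $e^{-2\gamma}=0.148$, the model computation gives the following at real points $x\ge v$:
\begin{itemize}
\item[(a)] if $e_{k+1}<z_*$, the contraction of $S_k$ in $U^h$ is at most $e^{-2\gamma}$;
\item[(b)] the contraction of $S_{N-1}$ in $U^h\sm[z_*,\infty)$ is at most $e^{-2\gamma}$.
\end{itemize}

\smallskip
{\it Proof of \eqref{goal}.} Let $P\subset U^{h+1}$ be a real piece, and let $k$ be the level of $F(P)$, so $h\le k<N$. By \eqref{triple}, the return domain $F^{k+1}(P)$ has modulus at least $\sigma_1-2\mu$ in a real disk with trace in $(e_1,e_0)$. This disk contains no critical value of $F^k$, so it lifts conformally into $S_k$. Hence $m(F(P),S_k)\ge\sigma_1-2\mu$. Put
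$$\nu=\gamma+\tfrac12(\sigma_1-2\mu)+(2-2^{-h})\mu\ \ge\ \gamma+\big(\tfrac34-2^{-10}\big)\sigma_1>1.882>\sigma_2/2.$$
Recall that $m(U^{h+1},W)\ge(2-2^{-h})\mu$.

If $e_{k+1}<z_*$, then (a) and the pointwise form of Lemma \ref{half} give $m(P,W)\ge\nu$. This applies to $P=W'$. So such pieces are $\nu$-separated from $W'$ by (S1).

If $e_{k+1}\ge z_*$, then $F^{-1}(U^h\sm[z_*,\infty))$ misses $[P\rangle$. By (b), the triple
$$\big((2-2^{-h})\mu,\ \gamma+\tfrac12\max(\sigma_1-2\mu,0),\ 0\big)$$
is admissible for $(W',P)$, with $\Delta=\Delta'=U^{h+1}$. Its sum is at least $\nu$.

There remain the real pieces $P$ of level $k\le h$. Lifting \eqref{triple} gives a triple $(2^{-k}c,2^{-k}a,b)$ for $(U^{k+1},P)$ in $U^k$. We have $m(U^k,W)\ge(2-2^{1-k})\mu$. By (a) and \eqref{mu}, $m(W',U^{k+1})\ge\gamma+(2^{-k}-2^{-h})\mu$. By (S2) and \eqref{triple}, the separation of $(W',P)$ is at least
$$\gamma+(2-2^{-k}-2^{-h})\mu+2^{-k}(c+a)+b\ \ge\ \gamma+(1-2^{-h})\sigma_1>\sigma_2/2.$$
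So \eqref{goal} holds, a contradiction.
\end{proof}

\begin{lemma}\label{find}
In case {\rm(B)} of Theorem \ref{lyubich}, with $n_0\ge4$, some $W_i$ is saddle-node with $N\ge n_0-2$.
\end{lemma}

\begin{proof}
We have $t_0\le q$. Let $i$ be the last index with $t_i\le q$. Then $t_0+\dots+t_i\le2q$, so $g^{2q}$ sends the ends of the trace of $W_i$ to $\pm\alpha$. It sends the symmetric interval with endpoint $G^{n_0-2}(0)$ into $T\subset(-\alpha,\alpha)$. So this interval lies in $W_i$.

Thus $0$ returns to $W_i$ by time $q<p$, and $W_i$ is not terminal. Before time $t_{i+1}>q$, the returns of $0$ to $W_i$ are $F(0),\dots,F^N(0)$. They lie in $U^{N-k}\sm U^{N-k+1}$ for $k=1,\dots,N$ respectively, so their absolute values increase. But $g^q(0)$ is closer to $0$ than all earlier points of the critical orbit. Hence $F=G$, and the claim follows.
\end{proof}

\subsection{The terminal domain}
Let $W$ be the terminal domain, $V$ its predecessor, and $H=g^t:W\to V$. By \eqref{all} and \eqref{mu}, $F=g^p:U\to W$ is quadratic-like. Its Julia set is $K'$ \cite[Theorem 7.1]{Mc1}. Put $\Omega'=\beta\,\Omega$.

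\begin{lemma}\label{end}
If $p$ is larger than an absolute constant, then the renormalization of $g$ is wide, $\Omega'\subset W$, and $\|\Omega'\|_W\le0.1$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{lyubich} with $n_0=N_0+4$ and a large $M_0$.

\smallskip
{\it Case} (B). By Lemma \ref{find} and Propositions \ref{gain} and \ref{persist}, $(V,W)$ is $\sigma_2$-good for $m$. Let $\lambda=\sqrt{43}$ and $\Gamma(s)=\frac12\log\cosh2s=\artanh(\tanh^2s)$. Under a double cover, a point at distance $s$ from the critical point goes to a point at distance $\Gamma(s)$ from the critical value.

Let $s_0=\frac12\artanh0.1$. Then $\cosh2\lambda s_0>1.224>11/9=e^{4s_0}$. Since $\Gamma$ is convex and $\Gamma(0)=0$,
\begin{equation}\label{Gamma}
\Gamma(\lambda s)\le2s\quad\Longrightarrow\quad s<s_0.
\end{equation}

Apply (G3) to the landing domain $L_0\ni H(0)$. Then $g^p$ is a double cover $\tilde\Delta=H^{-1}(\Delta_{L_0})\to\Delta$, and
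$$m(\tilde\Delta,\Delta)\ge\tfrac12m(\Delta_{L_0},V)+m(W,\Delta)\ge\log\lambda.$$
Let $s=d_\Delta(0,\beta)$. Traces are geodesics, so $d_{\tilde\Delta}(0,\beta)\ge\lambda s$. As $g^p(I')\subset I'$, we get $\Gamma(\lambda s)\le2s$, and so $s<s_0$. If $(-R,R)$ is the trace of $\Delta$, then $\Delta\subset\C_{(-R,R)}$, so $s\ge\frac12\artanh(\beta/R)$. Thus $R>10\beta$, and the renormalization is wide.

Now let $s=d_W(0,\beta)$. By (G1),
$$\Gamma(s)=d_V(H(0),H(\beta))\le\lambda^{-1}d_{L_0}(H(0),H(\beta))\le2s/\lambda.$$
By \eqref{Gamma}, $\Gamma(s)<2s_0$, that is, $\tanh^2s<0.1$. Let $\psi:\D\to W$ be the odd increasing real uniformization and $\omega=\sqrt{0.1}$. Then $\pm\beta\in\psi(\D_\omega)$.

Write $\psi(z)^2=\phi(w)$ with $w=z^2$ and $\phi$ univalent, and let $r=|w|\le0.1$. The classical distortion bounds for $\phi$ give
$$\operatorname{Re}\Big(1+\frac{z\psi''}{\psi'}\Big)=\operatorname{Re}\Big(2+\frac{2w\phi''}{\phi'}-\frac{w\phi'}{\phi}\Big)\ge\frac{1-10r+r^2}{1-r^2}>0,$$
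and $|\psi(z)|\ge\frac{1-\omega^2}{1+\omega^2}\psi(\omega)>0.8\beta$ for $|z|=\omega$. So $\psi(\D_\omega)$ is convex and contains $\D_{0.8\beta}$. Hence it contains $\Omega'$, and $\|\Omega'\|_W\le\omega^2$.

\smallskip
{\it Case} (A). Rescale so that $\beta=1$. As $M_0\to\infty$, the quadratic-like restrictions of $g^p$ approach a compact family of quadratic polynomials, and their domains and ranges exhaust $\C$ \cite[\S5.2]{Mc1}. In particular the renormalization is wide for large $M_0$.

We claim that $\diam W\to\infty$ as $M_0\to\infty$. Otherwise, along a sequence, $g^p(\overline W)=g^{p-t}(\overline V)$ is bounded, and so lies in the quadratic-like domain. Consider the following disjoint $g^p$-invariant sets: the fixed point $-\alpha$, and the $p$ intervals of the cycle of $I'$. The set $\overline V$ contains two of them, because $V$ is either $V_0$ or a non-terminal domain. Their images under $g^{p-t}$ lie in two different sets of this list, and the $g^p$-orbits of these images stay in the quadratic-like domain. So both images lie in $K'\cap\R=I'$, which is impossible.

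Since $g^p(U)=W$, also $\diam U\to\infty$. As $M(U,W)\ge\sigma_0/4$, the Koebe Theorem shows that $W$ contains a disk about $0$ of radius comparable to $\diam U$. So $W\supset\D_4$ for large $M_0$, and $\|\Omega'\|_W\le1/16$.
\end{proof}

\section{Lebesgue measure and dimension of the Julia set}

Let $\bar p\ge3$ be the constant of Lemma \ref{end}.

\begin{prop}\label{step}
Let $g$ be wide with $p\ge\bar p$. Let $\Phi$ be the family of all univalent branches of $g^{-k}$, $k\ge0$, on the terminal domain $W$. Then $\varphi(W)\subset\Omega$ for $\varphi\in\Phi$, and for every $u$ holomorphic on $\Omega$,
$$\sum_{\varphi\in\Phi}\int_{\varphi(\Omega')}|u|^2\,dA\le0.96\int_\Omega|u|^2\,dA.$$
If the orbit of $z\in K$ first meets $K'$ at time $k$, then the local inverse of $g^k$ at $z$ extends to a member of $\Phi$.
\end{prop}

\begin{proof}
Let $E\subset W$ be the set of points that never return to $W$. The sets $\varphi(E)$ are disjoint, since an orbit has at most one last visit to $W$. They consist of points whose orbits meet $W$. Hence
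$$\xi(W)\sum_\varphi\int_{\varphi(W)}|u|^2\le\sum_\varphi\int_{\varphi(E)}|u|^2\le\eta(W)\int_\Omega|u|^2.$$
The inequality now follows from \eqref{all} and Lemma \ref{end}.

For the last assertion, pull $W$ back along the orbit of $z$. Suppose that the pullback contains $0$ at some time $j<k$. The critical orbit visits $W$ only at multiples of $p$. So $k-j=np$ for some $n\ge 1$, and this pullback is $F^{-n}(W)$. Then $g^j(z)\in F^{-n}(K')=K'$, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{decay}.}
By Lemma \ref{end} and induction, all renormalizations of $f_c$ are wide. Undo the rescalings. This gives domains $\Omega_n=\frac12|I_n|\,\Omega$ with $K_n\subset\overline\Omega_n$, and families of branches $\Phi_n$ from level $n+1$ to level $n$. Let $\Psi_n$ consist of the compositions $\varphi_0\circ\dots\circ\varphi_{n-1}$ with $\varphi_j\in\Phi_j$. Applying Proposition \ref{step} to $u=\psi'$, $\psi\in\Psi_j$, for $j=0,\dots,n-1$, we obtain
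\begin{equation}\label{sum}
\sum_{\psi\in\Psi_n}\area\psi(\Omega_n)\le(0.96)^n\area\Omega_0.
\end{equation}
A first landing in $K_n$ is a composition of first landings in $K_1,\dots,K_n$. So its inverse branch belongs to $\Psi_n$. By the mean value inequality, $\area\psi(\Omega_n)\ge\pi(0.4|I_n|)^2|\psi'(0)|^2$, and the theorem follows.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{area}.}
A real quadratic polynomial has no irrationally indifferent cycles. So by \cite{L1,Sh} we may assume that $f_c$ is infinitely renormalizable. For each $n$, almost every point of $J(f_c)$ lands in $K_n$ \cite[Theorem 8.2]{Mc1}. If all periods are at least $\bar p$, then \eqref{sum} gives $\area J(f_c)\le(0.96)^n\area\Omega_0$ for every $n$. So the area is zero.

If this holds only from some level $n$ on, straighten the $n$-th renormalization to a real polynomial. Quasiconformal maps preserve null sets, so $\area K_n=0$, and again $\area J(f_c)=0$.
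\qed

\medskip
\noindent{\it Proof of Theorem \ref{dim}.}
The polynomial $f_c$ is hybrid equivalent to a periodic point $f_*$ of renormalization \cite{Su,Mc2}. We use the trichotomy of \cite{AL2}, also recalled in \cite[\S2]{DS}. Let $\eta_n$ be the relative area of the set of points whose $f_*$-orbits enter a suitable neighborhood of $0$ of the size of the $n$-th little Julia set. Then either $\HD(J(f_*))<2$, or $\eta_n\asymp1/n$, or $\inf\eta_n>0$. So it suffices to show that $\eta_n$ decays exponentially.

Choose self-similar pre-renormalizations $\mathbb U_n\to\mathbb V_n$ of $f_*$, with moduli bounded below and with no postcritical points in $\mathbb V_n\sm\mathbb U_n$ \cite[\S2.6]{AL2}. The neighborhood defining $\eta_n$ lies in $\mathbb U_{n-j}$ for a fixed $j$. Transfer these domains to $f_c$ by the quasiconformal conjugacy, keeping their names. The moduli remain bounded below, and $\diam\mathbb U_n\asymp|I_n|$.

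Suppose that an orbit first enters $\mathbb U_n$ at time $k$, and pull $\mathbb V_n$ back along it. Suppose that, at an earlier time, the pullback contained $0$ or the pullback of $K_n$ met $K_n$. Then it would be a pullback of $\mathbb V_n$ under an iterate of the pre-renormalization, so it would lie in $\mathbb U_n$. This is impossible. Hence the branch is univalent on $\mathbb V_n$ and is one of those counted in $\Xi_n$.

By the Koebe Theorem and Theorem \ref{decay}, the points that enter $\mathbb U_n$ have area $O(|I_n|^2\,\Xi_n)=O(0.96^n)$. Quasiconformal maps distort areas at most by a power \cite{As}, so $\eta_n$ decays exponentially. Thus $\HD(J(f_*))<2$. This property is quasiconformally invariant \cite{As}, so $\HD(J(f_c))<2$.

Finally, there are finitely many real combinatorics of each period, and each stationary one determines a single parameter $c$ \cite{Su}.
\qed

\begin{thebibliography}{AKLS}

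\bibitem[As]{As} K. Astala. Area distortion of quasiconformal mappings. Acta Math. 173 (1994), 37--60.

\bibitem[AKLS]{AKLS} A. Avila, J. Kahn, M. Lyubich and W. Shen. Combinatorial rigidity for unicritical polynomials. Ann. of Math. 170 (2009), 783--797.

\bibitem[AL1]{AL1} A. Avila and M. Lyubich. Examples of Feigenbaum Julia sets with small Hausdorff dimension. In: Dynamics on the Riemann sphere, EMS, 2006, 71--87.

\bibitem[AL2]{AL2} A. Avila and M. Lyubich. Hausdorff dimension and conformal measures of Feigenbaum Julia sets. J. Amer. Math. Soc. 21 (2008), 305--363. Section numbers refer to arXiv:math/0408290.

\bibitem[AL3]{AL3} A. Avila and M. Lyubich. Lebesgue measure of Feigenbaum Julia sets. Ann. of Math. 195 (2022), 1--88.

\bibitem[BH]{BH} B. Branner and J.H. Hubbard. The iteration of cubic polynomials, II. Acta Math. 169 (1992), 229--325.

\bibitem[BC]{BC} X. Buff and A. Ch\'eritat. Quadratic Julia sets with positive area. Ann. of Math. 176 (2012), 673--746.

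\bibitem[C]{C} T. Carleman. Zur Theorie der Minimalfl\"achen. Math. Z. 9 (1921), 154--160.

\bibitem[DH]{DH} A. Douady and J.H. Hubbard. On the dynamics of polynomial-like mappings. Ann. Sci. \'Ec. Norm. Sup. 18 (1985), 287--343.

\bibitem[DL]{DL} D. Dudko and M. Lyubich. Local connectivity of the Mandelbrot set at some satellite parameters of bounded type. Geom. Funct. Anal. 33 (2023), 912--1047.

\bibitem[DS]{DS} A. Dudko and S. Sutherland. On the Lebesgue measure of the Feigenbaum Julia set. Invent. Math. 221 (2020), 167--202.

\bibitem[GS]{GS} J. Graczyk and G. \'Swi\k{a}tek. Generic hyperbolicity in the logistic family. Ann. of Math. 146 (1997), 1--52.

\bibitem[H]{H} B. Hinkle. Parabolic limits of renormalization. Ergodic Theory Dynam. Systems 20 (2000), 173--229.

\bibitem[LvS]{LvS} G. Levin and S. van Strien. Local connectivity of the Julia set of real polynomials. Ann. of Math. 147 (1998), 471--541.

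\bibitem[L1]{L1} M. Lyubich. On the Lebesgue measure of the Julia set of a quadratic polynomial. Stony Brook IMS Preprint 1991/10, arXiv:math/9201285.

\bibitem[L2]{L2} M. Lyubich. Dynamics of quadratic polynomials, I--II. Acta Math. 178 (1997), 185--297.

\bibitem[LY]{LY} M. Lyubich and M. Yampolsky. Dynamics of quadratic polynomials: complex bounds for real maps. Ann. Inst. Fourier 47 (1997), 1219--1255.

\bibitem[Mc1]{Mc1} C. McMullen. Complex dynamics and renormalization. Princeton University Press, 1994.

\bibitem[Mc2]{Mc2} C. McMullen. Renormalization and 3-manifolds which fiber over the circle. Princeton University Press, 1996.

\bibitem[Sh]{Sh} M. Shishikura. Topological, geometric and complex analytic properties of Julia sets. Proc. ICM Z\"urich 1994, Birkh\"auser, 1995, 886--895.

\bibitem[Su]{Su} D. Sullivan. Bounds, quadratic differentials, and renormalization conjectures. AMS Centennial Publications, vol. 2, 1992, 417--466.

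\bibitem[Y]{Y} B. Yarrington. Local connectivity and Lebesgue measure of polynomial Julia sets. Thesis, Stony Brook, 1995.

\bibitem[Z]{Z} R. Zhang. Zero area of quartic Fibonacci Julia sets. arXiv:2611.18993.

\end{thebibliography}

\end{document}
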